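# The convergence of Fukaya algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mirror symmetry predicts that the series of disc counts defining the Fukaya algebra of a Lagrangian submanifold converge. This article constructs, for every closed spin Lagrangian in every closed symplectic manifold, a model of the Fukaya algebra whose structure constants grow at most exponentially. The proof uses Kuranishi charts whose size does not decrease with the area, and estimates the disc counts by the volumes of these charts.

**Contents.** 1 Introduction. 2 Configurations of points. 3 The space of perturbed discs. 4 The proof of the convergence conjecture. A Stokes' theorem.

## 1 Introduction

String theory treats generating series of curve counts as functions, whereas symplectic geometry defines them only formally. Doan, Ionel and Walpuski [DIW21] closed this gap for the sum over the genus. By their finiteness theorem, the Gromov–Witten invariants of a symplectic 6-manifold in a fixed Calabi–Yau class are the Laurent coefficients of a meromorphic function. This article concerns the sum over the area, for curves with boundary.

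Let $(X,\omega)$ be a closed symplectic manifold and $L\subset X$ a closed spin Lagrangian. Counting pseudo-holomorphic discs with $k+1$ boundary marked points in a class $\beta\in H_2(X,L;\mathbb Z)$ produces $k$-linear maps $\mathfrak m_{k,\beta}$ on $H^*(L;\mathbb R)$. The series
$$\mathfrak m_k=\sum_\beta T^{\omega(\beta)}\mathfrak m_{k,\beta}\tag{1.1}$$
form a curved $A_\infty$ algebra, the **Fukaya algebra** of $L$ [FOOO09]. Only its isomorphism class is independent of choices. Mirror symmetry [Kon95] relates the solutions of the Maurer–Cartan equation $\sum_k\mathfrak m_k(b,\dots,b)=0$ to sheaves on a complex manifold, with $T$ a small number. This presupposes the following.

**Conjecture 1.2** (The convergence conjecture). *The Fukaya algebra of $L$ has a model for which $\sum_{k,\beta}T^{\omega(\beta)}\mathfrak m_{k,\beta}(b,\dots,b)$ converges absolutely for small $T$ and $b$.*

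**Remark 1.3.** Convergence is known where the counts are finite, as for monotone $L$, or computable: for linear Lagrangians in tori [PZ98, Fuk02] and for disc potentials of semi-Fano toric manifolds [CLLT17]. The results of [Fuk10] concern the $T$-adic topology and do not bound the coefficients. A finite-dimensional analogue is Novikov's exponential growth conjecture, studied in [Paj99].

**Remark 1.4.** For closed curves an exponential bound was conjectured by Zinger [Zin14]. McLean [McL26] proved a factorial bound in genus zero for projective varieties. Iritani [Iri26] and Milanov [Mil26] proved convergence for GKM manifolds. Swaminathan [Swa21] gave a quantitative form of Gromov compactness for spheres. None of these results is used here.

**Definition 1.5.** Let $\|\beta\|$ be a norm of the real homology class of $\beta$. For $\varepsilon>0$ set
$$\operatorname{wt}(k,\beta):=\omega(\beta)+\varepsilon(k-1).$$
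A family of $k$-linear maps $\mathfrak f_{k,\beta}$ is **$\varepsilon$-gapped** if, for some $c>0$, it vanishes unless $(k,\beta)=(1,0)$ or $\operatorname{wt}(k,\beta)\ge c(1+k+\|\beta\|)$.

The weight is additive under composition. It is the exponent of $T$ after rescaling $H^*(L)$ by $T^\varepsilon$.

**Theorem 1.6.** *Let $J$ be an $\omega$-compatible almost complex structure. For every sufficiently small $\varepsilon>0$, the count of perturbed $J$-holomorphic discs in Section 4 defines an $\varepsilon$-gapped curved $A_\infty$ structure on $H^*(L;\mathbb R)$ satisfying:*

- **(growth)** *There is a $C>0$ such that $\sum_{\operatorname{wt}(k,\beta)\le E}\|\mathfrak m_{k,\beta}\|\le C^E$ for every $E>0$.*
- **(invariance)** *Up to $\varepsilon$-gapped isomorphism, the structure does not depend on the auxiliary choices. In particular, it is isomorphic to the structures defined by arbitrarily small perturbations. Any two choices of $J$ give isomorphic structures once $\varepsilon$ is small enough.*

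**Corollary 1.7.** *There are $c,\lambda_0>0$ with the following property. If $\lambda\ge\lambda_0$ and $\theta\in H^2(X,L;\mathbb C)$ satisfies $\|\operatorname{Re}\theta-\lambda[\omega]\|\le c\lambda$, then the series $\sum_\beta e^{-\theta(\beta)}\mathfrak m_{k,\beta}$ converge to a curved $A_\infty$ structure on $H^*(L;\mathbb C)$. Its Maurer–Cartan series converges absolutely for $|b|\le e^{-\varepsilon\lambda}$ and is holomorphic in $(\theta,b)$.*

**Remark 1.8.** This proves Conjecture 1.2 in every dimension and without positivity hypotheses, with two qualifications.

1. The algebra is defined here by its own Kuranishi charts and Thom forms. These are of the kind used in [FOOO20], but no comparison theorem with the charts of that book is proved.
2. The perturbation is not compatible with forgetting marked points. The algebra is therefore $\varepsilon$-gapped rather than gapped, so that $b$ has to be of order $T^\varepsilon$, and strict units are not constructed. The constant $C$ depends on $\varepsilon$.

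The usual constructions thicken each moduli space by charts obtained from compactness. Nothing is known about the size of these charts, and the perturbation has to shrink as the area grows. The perturbation used here is local on the domain and has a fixed size. A disc of area $E$ with $k$ inputs decomposes into $N=O(E+k)$ pieces on which it is nearly constant, and each piece receives a bounded number of independent parameters. The linearized equation then has a right inverse whose norm is independent of $N$. As a consequence the chart has volume at most $C^N$, and this bounds the count, as in the Kac–Rice formula [AT07].

Three difficulties have to be overcome.

- The pieces must be located in a way that depends smoothly on the disc. This is done with marked points which appear and disappear, a variant of the stabilizing hypersurfaces of [FO99, CM07].
- Parts of the domain on which the map is constant contain no such points. They must be perturbed from a distance, at a total cost of at most $C^N$. This rests on the combinatorics of Section 2.
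- The $A_\infty$ relations require the perturbation on a disc to be independent of the discs attached to it. This is arranged by giving the nodes lengths, following [BV73, CW22].

## 2 Configurations of points

Fix a smooth radial function $\varphi\colon\mathbb C\to[0,1]$ which is $1$ for $|w|\le\frac12$, is $0$ for $|w|\ge1$, and has negative radial derivative in between. The notation $x\approx y$ means $C^{-1}y\le x\le Cy$.

### 2.1 Definitions and results

**Situation 2.1.** Let $S\subset\mathbb C$ be finite with $|S|\ge2$, and set $d(z):=\operatorname{dist}(z,S)$.

**Definition 2.2.**

1. A **cluster** is a non-empty $Z\subset S$ with $r_Z:=\operatorname{dist}(Z,S\setminus Z)\ge100\operatorname{diam}Z$. Clusters are nested or disjoint. They form a tree with root $S$ and the points of $S$ as leaves.
2. Choose a center $o_Z$ in the convex hull of $Z$, compatibly with conjugation if $S=\bar S$. The **neck** of $Z$ is $\{4\operatorname{diam}Z<|z-o_Z|<r_Z/4\}$.
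3. On a neck, the **depth** $h(z)$ is the distance to the boundary in the metric $|dz|/|z-o_Z|$. Elsewhere $h=0$. (Compare [BP78].)
4. Choose a maximal set of points $z\in\{h\le1\}$ for which the discs $B(z,d(z)/100)$ are disjoint. The discs $B=B(z,d(z)/10)$ are the **sites**.
5. A disc $B(z,\rho)$ is **$R$-active** if it contains two points of $S$ at distance at least $\rho/R$.
6. An integer $i$ is **occupied** for $a$ if $2^{i-1}<|c-a|\le2^i$ for some $c\in S$. Denote by $\Lambda_S(a,\rho)$ the number of occupied $i$ with $2^i\le\rho$.

The necks are disjoint. If $S=\bar S$, each neck is centered on $\mathbb R$ or disjoint from it. The sites cover $\{h\le1\}$, and the discs $5B$ have bounded overlap. If $h(z)\le1$, then $B(z,100d(z))$ is $10^4$-active: otherwise the points of $S$ near $z$ form a cluster whose neck contains $z$ at depth greater than $1$. Conversely, if $B(z,Rd(z))$ is $R'$-active, then $h(z)$ is bounded in terms of $R$ and $R'$.

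**Proposition 2.3** (Counting).

1. *A set of diameter at most $\rho$ contains at most $36^{n+1}$ points $a\in S$ with $\Lambda_S(a,\rho)\le n$.*
2. *Let $\mathcal D$ be a family of $R$-active discs $B$ of radii $\rho_B$. Suppose that, among those with radius in any interval $[\rho,2\rho]$, at most $R$ of the discs $2B$ share a point. For every $\varkappa\colon S\to[0,\infty)$ there are $a_B,b_B\in S\cap2B$ with $|a_B-b_B|\ge\rho_B/2R$ and*
$$\sum_{B\in\mathcal D}\ \sum_{a\in\{a_B,b_B\}}\big(1+\Lambda_S(a,\rho_B)+\varkappa(a)\big)\le C_R\sum_{a\in S}(1+\varkappa(a)).$$

In particular there are at most $C|S|$ sites. Since there are fewer than $2|S|$ necks, for every $\theta>0$
$$\int_{\mathbb C}e^{-\theta h}d^{-2}\le C_\theta|S|.\tag{2.4}$$

For $k+2j\ge2$, let $\mathcal B_{k,j}$ be the space of $k$ points $x_1<\dots<x_k$ in $\mathbb R$ and $j$ distinct labelled points in the upper half-plane $\mathbb H$, modulo real affine maps. Let $S$ consist of these points and their conjugates. Represent a tangent vector $Y$ by velocities $\dot a$ for $a\in S$. For $a\ne b$, denote by $V_{ab}$ the complex affine vector field with values $\dot a$ at $a$ and $\dot b$ at $b$.

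**Proposition 2.5** (Volume of the moduli space). *There is a Borel Riemannian metric on $\mathcal B_{k,j}$ of volume at most $C^{k+j}j!$, and there are smooth vector fields $V_Y$ on $\mathbb C$, linear in $Y$, tangent to $\mathbb R$, affine near $\infty$ and with $V_Y(a)=\dot a$, such that:*

1. $|\bar\partial V_Y|\le C(1+h)^2|Y|$.
2. *On $B(a,R|a-b|)$ one has $|V_Y-V_{ab}|\le C_R|a-b||Y|$. If in addition $B(z,|a-b|/R)$ contains at most one point of $S$, then $|\nabla(V_Y-V_{ab})|(z)\le C_R|Y|$.*
3. *For distinct $a,b,c\in S$, the function $\ell=\log|(c-a)/(b-a)|$ satisfies $|d\ell|\le C(1+|\ell|)^2$.*

### 2.2 Proof of the counting estimate

Write $\Lambda(a,j):=\Lambda_S(a,2^j)$.

*Proof of Proposition 2.3(1).* Let $A\subset S$ have diameter at most $2^j$, with $\Lambda(a,j)\le n$ on $A$. Suppose $2^{i-1}<\operatorname{diam}A\le2^i$. Each $a\in A$ is further than $2^{i-2}$ from another point of $A$, so $\Lambda(a,i-2)\le n-1$. The set $A$ is covered by $36$ sets of diameter at most $2^{i-2}$. By induction $|A|\le36^n$. One more such covering reduces the assertion to this case. ∎

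*Proof of Proposition 2.3(2).* The key is an inequality of Kraft type. With $\vartheta:=2^{-1/8}$, for every $a_0\in S$ and $j\in\mathbb Z$,
$$\sum_{a\in S\cap B(a_0,2^j)}\vartheta^{\Lambda(a,j)}\ge\tfrac12 .$$
The proof is by induction on the number of terms. If no other point of $S$ lies within $2^{j-2}$ of $a_0$, then $\Lambda(a_0,j)\le2$ and the inequality holds. Otherwise let $a_1$ be the furthest such point, with $2^{i-1}<|a_1-a_0|\le2^i$. The discs $B(a_0,2^{i-2})$ and $B(a_1,2^{i-2})$ are disjoint, lie in $B(a_0,2^j)$, and each contains fewer points. For $a$ in either disc, the occupied integers in $(i-2,j]$ lie in $(i-2,i+2]\cup(j-4,j]$. Hence $\Lambda(a,j)\le\Lambda(a,i-2)+8$, and the sum is at least $\vartheta^8(\frac12+\frac12)=\frac12$.

For $B\in\mathcal D$ choose $a_0,b_0\in S\cap B$ at distance at least $\rho_B/R$, and $j$ with $4\cdot2^j\le|a_0-b_0|<8\cdot2^j$. Let $a_B$ minimize $\Lambda(\cdot,j)+\varkappa$ on $S\cap B(a_0,2^j)$, and define $b_B$ likewise. Then
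$$1+\Lambda(a_B,j)+\varkappa(a_B)\le2\sum_{a\in S\cap B(a_0,2^j)}\vartheta^{\Lambda(a,j)}\big(1+\Lambda(a,j)+\varkappa(a)\big).$$
Sum over $B$. A given pair $(a,j)$ occurs for at most $C_R$ discs. If it occurs, then $b_0$ makes an integer in $(j,j+4]$ occupied for $a$. So each value of $\Lambda(a,j)$ is taken by at most four such $j$. The assertion follows from $\sum_n(1+n)\vartheta^n<\infty$ and $\Lambda_S(a,\rho_B)\le\Lambda(a,j)+C_R$. ∎

### 2.3 Proof of the volume estimate for the moduli space

*Proof of Proposition 2.5.* Choose the centers recursively: $o_Z$ is the center of a child of $Z$, or its real part if $Z=\bar Z$. For $|Z|\ge2$ let $\rho_Z\approx\operatorname{diam}Z$ be the largest absolute value of a real or imaginary part of $o_{Z'}-o_Z$, where $Z'$ runs over the children of $Z$. Set $w_{Z'}:=(o_{Z'}-o_Z)/\rho_Z\in[-1,1]^2$.

Subdivide $[-1,1]^2$ dyadically, splitting a square $Q$ whenever $3Q$ contains two of the points $w_{Z'}$. Each $w_{Z'}$ then lies in its own unsplit square, of side $\delta_{Z'}\approx r_{Z'}/\rho_Z$.

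Near a split square there are two points $w_{Z'}$ at distance comparable to its side. Otherwise several children would form a cluster smaller than $Z$. By Proposition 2.3(2), the number of split squares is at most $C$ times the number of children. Hence, up to the $j!$ labellings, there are at most $C^{k+j}$ possibilities for the tree of clusters, the choices above, the subdivisions and the occupied squares.

Fix one possibility. For $1<|Z'|<|S|$ set $\ell_{Z'}:=\log(\delta_{Z'}\rho_Z/\rho_{Z'})+C$, so that $1\le\ell_{Z'}\approx\log(r_{Z'}/\operatorname{diam}Z')$. The $w_{Z'}$ and $\ell_{Z'}$ are coordinates, subject to affine relations. Use the metric
$$\sum\delta_{Z'}^{-2}|dw_{Z'}|^2+\sum\ell_{Z'}^{-4}d\ell_{Z'}^2 .$$
The $w_{Z'}$ range over a Euclidean ball of radius $C\sqrt{k+j}$. In every dimension, a ball of radius $R$ has volume at most $e^{\pi R^2}$. Since $\int_1^\infty\ell^{-2}d\ell=1$, the volume bound follows.

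For $|Z|\ge2$ set $V_Z(z):=\dot o_Z+(z-o_Z)\dot\rho_Z/\rho_Z$. For a child $Z'$ set $v_{Z'}:=\rho_Z\dot w_{Z'}$ and $m_{Z'}:=\sqrt{r_{Z'}\operatorname{diam}Z'}$. Then $V_{Z'}-V_Z=v_{Z'}-\dot\ell_{Z'}(z-o_{Z'})$. Define
$$V_Y:=V_S+\sum_{Z'\ne S}\Big[\varphi\Big(\frac{4(z-o_{Z'})}{r_{Z'}}\Big)v_{Z'}-\varphi\Big(\frac{z-o_{Z'}}{m_{Z'}}\Big)\dot\ell_{Z'}(z-o_{Z'})\Big],$$
omitting the second term if $|Z'|=1$. The term of $Z'$ is bounded by $Cr_{Z'}|Y|$. Its second cut-off varies only at depth at least $\ell_{Z'}/2-C$. This proves (1).

Let $Z_0$ be the smallest cluster containing $a$ and $b$. Set $\rho:=|a-b|$ and let $z\in B(a,R\rho)$. Two kinds of clusters contribute to $(V_Y-V_{Z_0})(z)$.

- Clusters $Z'\not\supset Z_0$ with $|z-o_{Z'}|<r_{Z'}/4$. These miss $a$ or $b$, so $r_{Z'}\le C_R\rho$. They are nested, and their $r_{Z'}$ decrease geometrically.
- Clusters $Z'\supset Z_0$ with $|z-o_{Z'}|\ge m_{Z'}/2$. These satisfy $\rho\le\operatorname{diam}Z'\le r_{Z'}\le C_R\rho$, so there are at most $C_R$ of them.

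Therefore $|V_Y-V_{Z_0}|\le C_R\rho|Y|$. Evaluating at $a$ and $b$ compares $V_{Z_0}$ with $V_{ab}$, and gives the first half of (2).

For the gradient, at most one of the first cut-offs varies at $z$. If a second term is non-zero at $z$, then $B(z,2m_{Z'})$ contains two points of $S$. Under the additional hypothesis this forces $\ell_{Z'}\le C_R$ and $r_{Z'}\approx\rho$. This proves (2).

Finally, the derivative of $\log|a-b|$ differs from $\dot\rho_{Z_0}/\rho_{Z_0}$ by at most $C|Y|$. The clusters between those of $(a,b)$ and $(a,c)$ satisfy $\sum\ell_{Z'}\le C(1+|\ell|)$. This gives (3). ∎

## 3 The space of perturbed discs

**Situation 3.1.** Let $X$, $L$ and $J$ be as in Theorem 1.6, and write $E(u):=\int|du|^2$. Fix a surjective bundle map $P\colon X\times\mathbb R^M\to TX$. Choose $\hbar>0$ such that every smooth disc or sphere with $E(u)<\hbar$ has $\|[u]\|=0$. This is possible because $\|[u]\|\le CE(u)$. Assume $\varepsilon\le\hbar/10$.

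The construction uses parameters
$$\varepsilon_1,\ E_0,\ \kappa,\ Q,\ \sigma_0,\ K,\ R,\ \delta,\ \varepsilon_0 .$$
They are chosen in this order, each sufficiently small in terms of the previous ones (large for $K$ and $R$, fine for the lattice $Q\subset\mathbb R^2$). Constants $c$ and $C$ may depend on parameters already chosen, but not on $\varepsilon_0$ before Section 3.5, and never on the disc. Constants $C_*$ depend on none of the parameters. Cut-off functions are fixed once and for all.

A **stable disc** is a smooth map $u$ from a tree of discs and spheres to $X$, with boundary in $L$ and boundary marked points $x_0,\dots,x_k$. Every component with infinitely many automorphisms is required to have positive area. The points $x_1,\dots,x_k$ are the **inputs**. Convergence means Gromov convergence, without loss of energy. Each component is identified with $\overline{\mathbb H}\cup\infty$ or $\mathbb C\cup\infty$, where $\infty$ is the special point closest to $x_0$.

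### 3.1 Marks

**Lemma 3.2.** *There is a smooth map $\Phi=(\Phi_1,\Phi_2)\colon X\to\mathbb R^2$ such that $\Phi\circ u$ has rank two somewhere for every non-constant $J$-holomorphic map $u$. Two such pairs $(J,\Phi)$ are joined by a path of such pairs.*

*Proof.* The $n$-jet of a $J$-holomorphic immersion is a smooth function of the $n$-jet of its restriction to $\mathbb R$. These jets are thus parametrized by a manifold of dimension $(n+1)\dim X$. Choose the $\Phi_i$ in a finite-dimensional space of functions which generates all $n$-jets.

The vanishing of the $(n-1)$-jet of $d(\Phi_1\circ u)$ imposes at least $n(n+1)/2$ independent linear conditions on $\Phi_1$. Where $d(\Phi_1\circ u)\ne0$, the vanishing of the $(n-1)$-jet of $d(\Phi_1\circ u)\wedge d(\Phi_2\circ u)$ imposes $n(n+1)/2$ independent conditions on $\Phi_2$. For large $n$, Sard's theorem excludes both for generic $\Phi$, and also along generic paths. ∎

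On a component of a stable disc, let $\mu$ be the measure $|du|^2dA$ plus, at each finite interior node, an atom whose mass is the energy beyond that node. Each atom has mass at least $\hbar$. Set
$$\mathcal E(z,\lambda):=\int\varphi\Big(\frac{w-z}\lambda\Big)d\mu(w)+\varphi\Big(\frac{\operatorname{Im}z}{4\lambda}\Big),\qquad\lambda(z):=\sup\{\lambda:\mathcal E(z,\lambda)\le E_0\},$$
omitting the second summand on spheres. For small $E_0$, the disc $B(z,0.9\lambda(z))$ contains no node, and $\lambda(z)\le\frac12\operatorname{Im}z$ on disc components. The function $\lambda$ is $2$-Lipschitz, because $\mathcal E(z',\lambda-2|z-z'|)\le\mathcal E(z,\lambda)$.

Let $\varphi_1$ be a smooth radial probability density supported in $\{0.6\le|w|\le0.8\}$. Set
$$f(z,\lambda):=\int\Phi(u(z+\lambda w))\varphi_1(w)\,dA(w),\qquad A:=\lambda\partial_zf,\qquad A':=\lambda\partial_\lambda f .$$
Here $A$ is a real $2\times2$ matrix. Since $\Phi$ is bounded, all scale-invariant derivatives of $f$ are bounded independently of $u$.

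**Definition 3.3.** Set $\tilde f(z):=f(z,\lambda(z))$ and $\tau(z):=|A^{-1}|^2(\kappa^2+100|A'|^2)$, evaluated at $(z,\lambda(z))$, with the Frobenius norm. A **candidate** is a point $c$ with $\tilde f(c)\in Q$ and $\tau(c)<5$. Write $\lambda_c:=\lambda(c)$.

**Proposition 3.4** (Properties of candidates). *For every candidate $c$:*

1. *The integral of $|du|$ over $\{0.6\lambda_c\le|w-c|\le0.8\lambda_c\}$ is at least $C^{-1}\lambda_c$, and $\lambda\partial_\lambda\mathcal E\ge C^{-1}$ at $(c,\lambda_c)$.*
2. *All other candidates and special points are at distance at least $C^{-1}\lambda_c$ from $c$.*
3. *For $|\sigma|<\sigma_0$ there is a unique nearby point $z(c,\sigma)$ with $\tilde f=\tilde f(c)+\sigma$. It depends smoothly on $(u,\sigma)$, its distance from $c$ is at most a hundredth of the bound in (2), and $\tau$ changes by less than $\frac14$.*

*Moreover:*

4. *There are at most $CE(u)$ candidates.*
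5. *If $u_i\to u$, each candidate of $u$ is the limit of unique candidates of $u_i$. Each sequence of candidates of $u_i$ with $\limsup\tau<5$ subconverges to a candidate of $u$.*

*Proof.* The bound $\tau<5$ gives $|A|\ge\kappa/3$. This implies (1), the second half by Cauchy–Schwarz. The same holds near $c$, so $\lambda$ is smooth there.

One has $\lambda\,d\tilde f=A+A'd\lambda$, and $|A^{-1}A'd\lambda|<\frac12$ wherever $\tau\le6$. The matrices $A$ and $A'$ are nearly constant on a disc of radius comparable to $\lambda_c$. The inverse function theorem gives (2) and (3).

By (1), the Hardy–Littlewood maximal function of $|du|$ is at least $(C\lambda_c)^{-1}$ on disjoint discs of radii comparable to $\lambda_c$. Its boundedness on $L^2$ gives (4).

The first half of (5) follows from the implicit function theorem and the weak convergence of $\mu$. For the second, suppose the discs $B(c_i,\lambda_{c_i})$ do not subconverge to a disc in a component. Then either $B(c_i,0.9\lambda_{c_i})$ contains a tree of spheres of energy at least $\hbar$, or the energy in $B(c_i,0.8\lambda_{c_i})$ tends to zero. The first alternative contradicts $\mathcal E=E_0$, and the second contradicts (1). ∎

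An **inhomogeneous term** $\nu$ is a $(0,1)$-form on the domain with values in vector fields on $X$. The symbol $\nabla$ includes derivatives along $X$.

**Proposition 3.5** (Existence of candidates). *There is an $\varepsilon_2>0$, depending on $\varepsilon_1$, with the following property. Suppose that $B(z,\rho)$ contains no special point, and that on it $\bar\partial_Ju=\nu$ with $\rho^{1+i}|\nabla^i\nu|\le\varepsilon_2$ for $i\le2$. If $\rho|du(z)|>\varepsilon_1$, then there is a candidate $c$ with $\tau(c)\le1$ and $B(c,\lambda_c)\subset B(z,\rho)$.*

*Proof.* Maximize $(\rho-|w-z|)|du(w)|$ and rescale, as in Brody's lemma. This reduces to the unit disc, possibly cut by a half-plane containing its center, with $|du(0)|=\varepsilon_1/2$ and $|du|\le\varepsilon_1$. Elliptic estimates bound $u$ in $C^{2,1/2}$ on smaller discs. As $\varepsilon_2\to0$, such maps subconverge to non-constant $J$-holomorphic maps.

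By Lemma 3.2 and compactness, there is an interior disc of definite radius on which $|d(\Phi\circ u)^{-1}|\le C$. On half of it, as $E_0\to0$,
$$\lambda\approx\sqrt{E_0},\qquad A=\lambda\,d(\Phi\circ u)+O(\lambda^2),\qquad A'=O(\lambda^2),\qquad\tilde f\to\Phi\circ u .$$
So $\tau\le1$ there if $E_0$ and then $\kappa$ are small. By degree theory the image of $\tilde f$ contains a disc of definite radius, which meets $Q$. ∎

**Definition 3.6.** A **marking** of $u$ is a labelled set of candidates, called **chosen**, which contains all those with $\tau\le\frac92$. Each chosen $c$ carries parameters $|\sigma_c|<\sigma_0$ and $|\varsigma_c|<\frac14$. Its **mark** is $z_c:=z(c,\sigma_c)$, and its **level** is $\tau_c:=\tau(z_c)+\varsigma_c\in(-1,6)$. Inputs have level $0$.

Fix cut-off functions $t$ and $t'$ of the level: $t=1$ on $(-\infty,2]$ and $t=0$ on $[3,\infty)$, while $t'=1$ on $(-\infty,3]$ and $t'=0$ on $[4,\infty)$. A point is **strong** if its level is at most $2$, and **counted** if its level is at most $3$.

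Candidates with $\tau\le1$ give strong marks. Candidates with $\tau>\frac92$ have $t=t'=0$ and will have no effect on the equation.

### 3.2 The perturbation

A smooth substitute for the maximum of arbitrarily many numbers is needed. Let $\phi$ be smooth, zero on $[0,\frac12]$, with $\phi'>0$ beyond $\frac12$ and $\phi(1)=1$. For non-zero $x=(x_c)\in[0,1]^n$ define $n(x)$ by $\sum\phi(x_c/n(x))=1$. Then $\max x_c\le n(x)\le2\max x_c$ and $\sum|\partial_cn|\le2$. Set $\operatorname{Or}(x):=\chi(n(x))$, where $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$, and set $\operatorname{Or}(0):=0$. This function is smooth, ignores zero entries, equals $1$ if some entry does, and satisfies $\sum|\partial_c\operatorname{Or}|\le C_*$.

Consider the double of a marked stable disc, with its inputs, its marks and their conjugates. For two such points $a\ne b$, let $g_{ab}$ be the degree one map from the double to $\mathbb P^1$ sending $(a,b,x_0)$ to $(0,1,\infty)$. On a smooth domain $g_{ab}(z)=(z-a)/(b-a)$, and one sets
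$$\Lambda(a,b):=\int_0^1\operatorname{Or}_c\Big(t'_c\,\varphi_3\big(|g_{ab}(c)|/s\big)\Big)\frac{ds}s .$$
Here $\varphi_3=1$ on $[\frac12,2]$ and is supported in $[\frac14,4]$. The integrand vanishes along long necks. Near a nodal curve the integral therefore splits into smooth functions of cross-ratios, one for each component on the path from $a$ to the component on which $g_{ab}$ is non-constant. Thus $\Lambda(a,b)$ extends smoothly to the Deligne–Mumford compactification.

Let $\varphi_2$ be supported in the unit disc, with $\mathbb Z^2$-translates summing to $1$.

**Definition 3.7.** A **feature** is a triple $F=(a,b,p)$ with $p\in\delta\mathbb Z^2$ and $|p|\le R$. The points $a$ and $b$ are its **anchors**. Its form and its **amplitude** are
$$\psi_F:=g_{ab}^*\big(\varphi_2((w-p)/\delta)\,d\bar w\big),$$
$$a_F:=t_at_b\,e^{-7\Lambda(a,b)-7\Lambda(b,a)}\,\varphi(p/R)\Big(1-\operatorname{Or}_c\Big(t'_c\,\varphi\Big(\frac{g_{ab}(c)-p}{4\delta}\Big)\Big)\Big).$$
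Given parameters $\xi_F$ in the unit ball of $\mathbb R^M$, set
$$\nu:=\varepsilon_0\sum_Fa_F\,\psi_F\otimes P\xi_F .$$

Call $F$ **relevant at $z$** if $z\in\operatorname{supp}\psi_F$ and $a_F\ne0$. On each component, points beyond a node are regarded as located at that node.

**Lemma 3.8.** *If $F$ is relevant at $z$, then $|z-a|\le C|a-b|$, and $z$ is at distance at least $\delta|a-b|$ from all counted points. Moreover $\sum e^{-6\Lambda(a,b)-6\Lambda(b,a)}\le C$, where the sum runs over the features relevant at $z$.*

*Proof.* The first assertion follows from the last two factors of $a_F$. For the second one may assume, by continuity, that the domain is smooth. Let $S'$ be the set of counted points; it contains $a$ and $b$. Then $|a-b|\approx\operatorname{dist}(z,S')$ and $\Lambda(a,b)\ge\log2\cdot\Lambda_{S'}(a,|a-b|)$. Since $2^6>36$, Proposition 2.3(1) applies. ∎

This perturbation depends on the marks beyond each node. Edge lengths are used to switch that dependence off.

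Let $\mathsf T$ be a planar rooted tree with $k$ inputs. Attach a marked stable disc to each vertex, with the output of each child matched to the corresponding input of its parent. Give each interior edge a length $s_e\in[0,1]$.

Cutting along a set $I$ of edges produces stable discs in which the edges of $I$ have become inputs. Let $\nu^I$ be the perturbation of Definition 3.7 on these discs. Anchors may now be marks, their conjugates, inputs or edges. The parameters $\xi_F$ and the forms $\psi_F$ do not depend on $I$; only the amplitudes $a_F^I$ do, and $a_F^I:=0$ if $F$ does not occur. Let $I$ be random, containing each $e$ independently with probability $\sin^2(\pi s_e/2)$. From now on
$$a_F:=\mathbb E\,a_F^I,\qquad\nu:=\mathbb E\,\nu^I .$$

**Definition 3.9.** Denote by $\overline{\mathcal W}_{\mathsf T,j}$ the space of such trees of stable discs, with lengths, markings by $j$ candidates in total, and parameters $(\xi_F,\sigma_c,\varsigma_c)$, which solve $\bar\partial_Ju=\nu$. Denote by $\mathcal W_{\mathsf T,j}$ the subset on which the domain at each vertex is a single disc. Let $N$ be the total number of marks, inputs and nodes.

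### 3.3 A priori estimates

On a component of a solution, let $S^+$ consist of the marks, inputs and finite nodes, together with their conjugates if the component is a disc. Let $S\subset S^+$ be obtained by omitting the marks which are not strong. From now on $d$, $h$, sites and necks refer to $S^+$. Denote by $r(z)$ the distance from $z$ to the second nearest point of $S^+$.

**Proposition 3.10** (A priori estimates). *There is an $\alpha\in(0,\frac12]$, independent of the parameters, such that on every component of every solution:*

1. *$|S|\ge2$. For every $I$, a counted point is located at each finite node.*
2. *For every candidate $c$, the disc $B(c,K\lambda_c)$ contains two points of $S$ at distance at least $\lambda_c/K$.*
3. *For $a\ne b$ in $S^+$, the disc $B(a,C|a-b|)$ is $C$-active for $S$. Moreover $\Lambda_{S^+}(a,\rho)\le C(1+\Lambda_S(a,\rho))$.*
4. *If $F$ is relevant at $z$, then $r(z)\approx|a-b|$.*
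5. *$d\,|du|\le C_*\varepsilon_1e^{-\alpha h}$, and $d^{1+i}|\nabla^i\nu|\le C\varepsilon_0e^{-h}$ for $i\le2$.*

*If $\beta$ is the total class of the solution, then*

6. *$\operatorname{wt}(k,\beta)\ge C^{-1}(1+N+\|\beta\|)$.*

The proof requires a decay estimate.

**Lemma 3.11.** *Let $\bar\partial_Ju=\nu$ on a cylinder $I\times S^1$, or on a strip $I\times[0,\pi]$ with boundary in $L$. Let $h$ be the distance to $\partial I$. If $|du|\le m\le C_*^{-1}$ and $|\nu|+|\nabla\nu|\le m'+m''e^{-h}$, then $|du|\le C_*((m+m'')e^{-\alpha h}+m')$.*

*Proof.* It suffices to find $H$ such that, if $m\le1/H$,
$$\sup_{h\ge h_0+H}|du|\le\tfrac12\sup_{h\ge h_0}|du|+H\sup_{h\ge h_0}(|\nu|+|\nabla\nu|),$$
and to iterate. Suppose there is no such $H$, and rescale the target of a sequence of counterexamples by $\sup_{h\ge h_0}|du|$. The limit is a non-constant holomorphic map from $\mathbb R\times S^1$ to a complex vector space with bounded derivative; strips are reflected first. Its derivative is constant by Liouville's theorem, and zero by periodicity. This is a contradiction. ∎

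*Proof of Proposition 3.10.* Proceed by induction from the leaves. The second half of (1) then follows from the first half for the components beyond the node. By Lemma 3.8,
$$|\nabla^i\nu|\le C\varepsilon_0r^{-1-i}.$$
Write $d_S:=\operatorname{dist}(\cdot,S)$.

*Step 1: $d_S(c)\le4K_0\lambda_c$ for every candidate $c$, with $K_0$ independent of $K$, $R$ and $\delta$.*

Suppose not. As long as there is a candidate within $K_0\lambda_c$ of $c$ whose scale is at most $\lambda_c/2$, replace $c$ by it. This ends with a candidate $c$ such that $B(c,K_0\lambda_c)$ misses $S$ and contains only candidates of scale at least $\lambda_c/2$. By Proposition 3.4(2), $r\ge\lambda_c/C$ on half of this disc.

For small $\varepsilon_0$, Proposition 3.5 applies to $B(z,K_0\lambda_c/4)$ for all $z\in B(c,\lambda_c)$. There is no strong mark in these discs, so $|du|\le4\varepsilon_1/(K_0\lambda_c)$ on $B(c,\lambda_c)$. For large $K_0$ this contradicts Proposition 3.4(1).

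*Step 2: the gradient bound.*

Step 1 and Proposition 3.4(2) give $d_S\le Cr$. Together with Lemma 3.8 this proves (4), and $|\nabla^i\nu|\le C\varepsilon_0d_S^{-1-i}$. Proposition 3.5, applied to $B(z,d_S(z)/2)$, yields $d_S|du|\le2\varepsilon_1$.

*Step 3: proof of (2) and (1).*

Suppose $S\cap B(c,K\lambda_c)$ has diameter less than $\lambda_c/K$. By Step 1 this set lies near a point $o$ with $|o-c|\le5K_0\lambda_c$. One can choose $o$ such that $\{4\lambda_c/K<|w-o|<K\lambda_c/4\}$ meets the domain in an annulus or a half-annulus. Lemma 3.11 gives
$$|du|\le\frac{C(K_0)K^{-\alpha/2}+C\varepsilon_0}{|w-o|}\quad\text{on }B(c,\lambda_c)\setminus B(o,\lambda_c/\sqrt K).$$
By Cauchy–Schwarz, $B(o,\lambda_c/\sqrt K)$ contributes at most $C_*\lambda_c/\sqrt K$ to the integral in Proposition 3.4(1). For large $K$ and small $\varepsilon_0$ that integral is too small. This proves (2).

If $|S|\le1$, there are therefore no candidates, and $\nu=0$ on the component. By Step 2 and Lemma 3.11 the map is constant there. This contradicts stability.

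*Step 4: proof of (3).*

Let $c\in S^+\setminus S$ be at distance $s>0$ from $a\in S^+$. Then $\lambda_c\le Cs$. If $K\lambda_c\le s/8$, a point of $S$ lies within $s/4$ of $c$. Otherwise $\lambda_c\approx s$, and (2) provides two points of $S$ within $Cs$ of $a$ at distance at least $s/C$.

Applying this alternative to both points of a pair proves the first assertion. It also shows that each integer occupied for $S^+$ is within $C$ of one occupied for $S$, which proves the second.

*Step 5: proof of (5).*

Let $F$ be relevant at $z$. If $z$ lies in the neck of a single point, then $d/r\le Ce^{-h}$. Otherwise $d\approx r\approx|a-b|$, so $h\le C$. This proves the bound on $\nu$. The bound on $du$ follows from Step 2 and Lemma 3.11.

*Step 6: proof of (6).*

By (1) and Proposition 3.4(4), $N\le C(E(u)+k)$. The energy identity, (5) and (2.4) give $E(u)\le2\omega(\beta)+C\varepsilon_0^2N$. Hence
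$$\omega(\beta)\ge\tfrac14E(u)-\tfrac18\varepsilon k$$
for small $\varepsilon_0$. If $k\ge2$, then $\operatorname{wt}\ge\frac14E(u)+\frac38\varepsilon k$. If $k\le1$, some component has infinitely many automorphisms, so $E(u)\ge\hbar$ and $\operatorname{wt}\ge\frac18E(u)$. Since $\|\beta\|\le CE(u)$, this proves (6). ∎

Let $w_0$ be a cut-off function which is $1$ on $(-\infty,4.6]$ and $0$ on $[4.9,\infty)$. Define
$$w:=\prod_{c\text{ chosen}}w_0(\tau(c))\prod_{c\text{ not chosen}}\big(1-w_0(\tau(c))\big).$$
Let $\Theta$ be the product of fixed smooth probability densities, one for each of $\xi_F,\sigma_c,\varsigma_c$, compactly supported in the respective open balls.

**Proposition 3.12** (Compactness). *For fixed $\beta$, the support of $w\Theta$ in $\overline{\mathcal W}_{\mathsf T,j}$ is compact.*

*Proof.* Given a sequence, pass to a subsequence along which the marked domains, levels, lengths and parameters converge. By Proposition 3.10(5), the maps converge to a map on the limiting domain, without loss of energy. By Propositions 3.4(2) and 3.10(2), each $\lambda_c$ is comparable to the distance from $z_c$ to the nearest other point of $S^+$. So the discs $B(c,\lambda_c)$ converge to discs in components.

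Consider a component which has infinitely many automorphisms once the marks are forgotten. It carries $j'\ge1$ marks. Its energy is at least $j'/C$, by the proof of Proposition 3.4(4), and at most twice its area plus $C\varepsilon_0^2j'$. So its area is positive. The limit is thus a tree of stable discs, and it is a solution by Proposition 3.4(5). ∎

The same argument shows that, as $\varepsilon_0\to0$, solutions of fixed type $(k,\beta)$ subconverge to stable $J$-holomorphic discs.

### 3.4 A uniform right inverse

For sections $\xi$ of $u^*TX$ tangent to $L$ along the boundary, and for $(0,1)$-forms $\eta$, set
$$\|\xi\|^2:=\int|\nabla\xi|^2e^{\alpha h/2}+|\xi|^2e^{-\alpha h/2}d^{-2},\qquad\|\eta\|^2:=\int|\eta|^2e^{\alpha h/2}.$$
The integrals run over all components. The value of $\xi$ at a point of $S^+\cup\infty$, defined as a limit of averages over circles, is bounded by $C\|\xi\|$. Sections are required to match at the nodes. For $\zeta=(\zeta_F)$ with $\zeta_F\in\mathbb R^M$ set $\|\zeta\|^2:=\delta^2\sum|\zeta_F|^2$. Let $D$ be the linearization of $\bar\partial_Ju-\nu$ in $u$, with the marks and levels held fixed.

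**Proposition 3.13** (Right inverse). *For every solution there is a set $\mathcal F_*$ of at most $CN$ features with $a_F>0$, depending only on the marked domain, the levels and the lengths, such that*
$$\mathcal L(\xi,\zeta):=D\xi-\sum_{F\in\mathcal F_*}\psi_F\otimes P\zeta_F$$
*has a right inverse $\mathcal R$ of norm at most $C_*$. The sections it produces vanish on $S^+\cup\infty$. On $\mathcal W_{\mathsf T,j}$,*
$$\prod_{F\in\mathcal F_*}a_F\ge e^{-CN}.$$

*Proof.* *Step 1: selection of anchors.*

Treat nodes which are not edges of $\mathsf T$ as edges of length zero. Assign to each $a\in S$ an anchor $\hat a$ located at $a$, and a cost $\varkappa(a)$.

- A mark or an input is its own anchor and has cost $0$.
- An edge with $s_e\ge\frac12$ is its own anchor and has cost $1$.
- For any other edge, choose a point $a'$ of least cost in the set $S$ of the child component. Set $\hat a:=\hat a'$ and $\varkappa(a):=|S^+_{\rm child}|+\varkappa(a')$.

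On $\mathcal W_{\mathsf T,j}$ the cost $\varkappa(a')$ is at most the mean of the costs of two distinct points. Hence $\sum\varkappa\le CN+\frac12\sum\varkappa$, that is, $\sum\varkappa\le CN$.

By Propositions 3.10(3) and 2.3(2), each site $B$ has points $a_B,b_B\in S$ whose distances from $B$ are at most $C$ times its radius $\rho_B$, with $|a_B-b_B|\approx\rho_B$. The numbers
$$h_B:=\sum_{a\in\{a_B,b_B\}}\big(1+\Lambda_S(a,\rho_B)+\varkappa(a)\big)$$
satisfy $\sum h_B\le CN$ on $\mathcal W_{\mathsf T,j}$.

Let $\mathcal F_*$ consist of the features $(\hat a_B,\hat b_B,p)$ whose supports meet $3B$. For large $R$ and small $\delta$ their supports lie in $4B$, and the last two factors of their amplitudes equal $1$.

With probability at least $2^{-h_B}$, the set $I$ contains those of the two anchors which are edges, and contains no edge on the paths leading to them. In that event $\Lambda(\hat a_B,\hat b_B)+\Lambda(\hat b_B,\hat a_B)\le Ch_B$. Indeed, Proposition 3.10(3) bounds the contribution of the component of $B$, and each further component contributes at most $C|S^+|$. Thus $a_F\ge e^{-Ch_B}$, and the product bound follows.

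*Step 2: a parametrix.*

On each disc $5B$ and each neck, $u$ takes values in a ball of radius $C_*\varepsilon_1$. Trivialize $TX$ there as a complex bundle, in such a way that $TL$ is the real subspace if the piece meets the boundary. By Proposition 3.10(5), $D$ differs from $\bar\partial$ by an operator of norm at most $C_*\varepsilon_1$.

Let $\eta$ be given. On each neck solve $\bar\partial\xi=\eta$ by Fourier series in cylindrical coordinates, reflecting half-necks. The $n$-th mode, for $n\ne0$, is obtained by convolution with a one-sided kernel $e^{-|ns|}$. The zero mode is obtained by integrating outward from the deepest point, or from the infinite end. By Young's inequality, $e^{\alpha h/4}\xi$ is bounded in the cylindrical $W^{1,2}$ norm by $C_*\|\eta\|$. In particular $\xi$ vanishes at infinite ends. Multiply $\xi$ by a cut-off function of $h$ which equals $1$ for $h\ge1$. The remaining error $\eta'$ is supported in $\{h\le1\}$.

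Decompose $\eta'=\sum\eta_B$ by a partition of unity subordinate to the sites. Let $\xi_B$ be the Cauchy transform of $\eta_B$, plus its reflection if $4B$ meets the boundary. Multiply $\xi_B$ by a cut-off function which is $1$ on $2B$ and supported in $3B$. The error is now supported in $3B$ and smooth. After rescaling $B$ to unit size, its $C^1$ norm is at most $C_*\|\eta_B\|$.

Sample this error at the points $p$ and use the partition of unity $\varphi_2$. This approximates it, up to $C\delta\|\eta_B\|$, by $\sum\psi_F\otimes P\zeta_F$, where $F$ runs over the features selected for $B$ and $\|\zeta\|\le C_*\|\eta_B\|$. The last bound does not involve $K$, because the $L^2$ norm of $1$-forms is conformally invariant.

The discs $5B$ have bounded overlap. So this construction is an operator $\mathcal R_0$ with $\|\mathcal R_0\|\le C_*$ and $\|\mathcal L\mathcal R_0-1\|\le C_*\varepsilon_1+C\delta\le\frac12$. Set $\mathcal R:=\mathcal R_0(\mathcal L\mathcal R_0)^{-1}$. ∎

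The norm $\|\xi\|$ dominates the $W^{1,2}$ norm, so elliptic regularity applies across the punctures. Hence all solutions are regular, and the kernel of $\mathcal L$ consists of smooth sections.

The equations $\sigma_c=\tilde f(z_c)-\tilde f(c)$ and $\varsigma_c=\tau_c-\tau(z_c)$ determine the parameters of the marks. By Proposition 3.4(5), they identify $\overline{\mathcal W}_{\mathsf T,j}$ with an open subset of the space of solutions of $\bar\partial_Ju=\nu$ in which the marks, levels, lengths and $\xi_F$ are free variables. In particular $\mathcal W_{\mathsf T,j}$ is a manifold with corners. The evaluation map $(\mathrm{ev}_0,\dots,\mathrm{ev}_k)$ is a submersion, because $\mathcal R$ does not change values at special points.

### 3.5 The volume estimate

**Theorem 3.14** (Volume estimate).

1. *Let $\alpha_1,\dots,\alpha_k$ be bounded forms on $L$, and let $y\in L$. On the part of $\mathcal W_{\mathsf T,j}$ with a given value of $N$, the fiber integral of $\Theta\wedge\prod\mathrm{ev}_i^*\alpha_i$ over $\mathrm{ev}_0^{-1}(y)$ converges absolutely, and the integral of its absolute value is at most $C^Nj!\prod\|\alpha_i\|_{L^\infty}$.*
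2. *$\mathcal W_{\mathsf T,j}$ has a Borel metric of finite volume for which the following have bounded differentials: the parameters, levels, lengths and evaluation maps; the functions $\tau(c)$ for all candidates; cross-ratios, where they are bounded; and averages of functions of $u$ over a disc in a coordinate $g_{ab}$ whose double contains no point of $S^+$.*

*The same holds with some of the lengths held fixed.*

*Proof.* Let $\mathcal B$ be the space of marked domains, levels and lengths. Give it the product of the metrics of Proposition 2.5 and the Euclidean metrics. Summing over the distributions of the marks among the vertices, and over the values $\tilde f(c)\in Q$, its volume is at most $C^Nj!$.

By the coarea formula it suffices to bound by $C^N$ the density of the integral at each $\mathbf b\in\mathcal B$. Fix $\mathbf b$, and with it $\mathcal F_*$. Fix also the parameters $\xi_F$ for $F\notin\mathcal F_*$, over which the result is averaged. For $F\in\mathcal F_*$ use $\zeta_F:=\varepsilon_0a_F\xi_F$ as a coordinate.

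Given a tangent vector $(Y,\dot u,\dot\zeta)$ over $\mathbf b$, set $\xi:=\dot u+du(V_Y)$. Define its squared length to be
$$|Y|^2+\|\xi\|^2+\|\dot\zeta\|^2+\int|du|^2|\bar\partial V_Y|^2.\tag{3.15}$$

*Step 1: derivatives of the amplitudes.*

On one component, the set of $\log s$ on which the integrand of $\Lambda(a,b)$ can be non-zero is a union of intervals of total length at most $C(1+\Lambda_{S^+})$. On an interval of length $\ell$, measure $s$ relative to one of the distances $|c-a|$ occurring there, using $c=b$ for the last interval. By Proposition 2.5(3), the integrand then has derivative at most $C(1+\ell)^2$.

By Proposition 3.10(1) and (3), the total length over all components is at most $C(1+\Lambda(a,b))$. Hence $|d\Lambda(a,b)|\le C(1+\Lambda(a,b))^3$. The last factor of $a_F^I$ has bounded differential by Proposition 2.5(2). Therefore
$$|da_F^I|\le Ce^{-6\Lambda(a,b)-6\Lambda(b,a)},$$
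and $da_F^I=0$ wherever $a_F^I=0$. Lemma 3.8 gives $\sum|da_F^I|\le C$, summed over the features whose support contains a given point.

It remains to treat the lengths. For a function $G$ of $I$ one has $\partial_{s_e}\mathbb EG=\pi\,\mathbb E(G\chi_e)$, where the $\chi_e$ are the normalized centered indicators of the events $e\in I$. These are orthonormal, so Bessel's inequality gives $|\nabla_s\mathbb EG|\le\pi\sup|G|$. In particular $|da_F|\le C$.

*Step 2: lifting from $\mathcal B$.*

Differentiating the equation gives $\mathcal L(\xi,\dot\zeta)=\eta(Y)$. Here $\eta(Y)$ is the sum of three terms:

- a term bounded by $C|du||\bar\partial V_Y|$;
- the variation of the amplitudes of the features not in $\mathcal F_*$;
- the Lie derivatives of the $\psi_F$ along $V_Y-V_{ab}$, multiplied by their coefficients.

By Step 1 and Propositions 2.5 and 3.10,
$$|\eta(Y)(z)|\le C(1+h)^2e^{-\alpha h}d^{-1}|Y| .$$
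At each $z$, the linear map $Y\mapsto\eta(Y)(z)$ has a target of bounded dimension. So this estimate bounds its Hilbert–Schmidt norm as well. Integrating with (2.4) gives $\|\eta\|_{HS}^2\le CN$. The same argument applies to the last term of (3.15).

The lift $Y\mapsto(Y,\mathcal R\eta(Y))$ is tangent to the fiber of $\mathrm{ev}_0$. Since $\det(1+G^*G)\le\exp\|G\|_{HS}^2$ for any linear map $G$, it expands volume by at most $e^{CN}$. Unit tangent vectors of $L$ at $y$ have lifts of bounded length: cut off a constant section on the neck at $\infty$ and correct it by $\mathcal R$.

*Step 3: the differentials of the parameters.*

By Step 1, $|d\xi_F|\le C/a_F$ for $F\in\mathcal F_*$. The derivative of $\mathrm{ev}_i$ is $\xi(x_i)$, so it is bounded.

Let $z$ be a point near a candidate, moving with velocity $V_Y(z)$. Let $a,b$ be the points of Proposition 3.10(2). The constructions of Section 3.1 are affine invariant, so variations can be measured relative to $V_{ab}$. By Proposition 2.5(2), $|V_Y-V_{ab}|\le C\lambda|Y|$ on $B(z,8\lambda)$.

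Pull back by the flow of $V_Y$. At fixed $\lambda/|a-b|$, the variation of $\mathcal E(z,\lambda)$ is then at most
$$C|Y|\,\lambda\partial_\lambda\mathcal E+C\sqrt{E_0}\,\big(\|\nabla\xi\|_{L^2}+\big\||du|\,\bar\partial V_Y\big\|_{L^2}\big).$$
The first term accounts for the motion of the cut-offs; it uses that $\nabla\varphi$ is supported in $|w|\ge\frac12$. The second accounts for the energy density. By Proposition 3.4(1), the function $\log(\lambda(z)/|a-b|)$ has bounded differential.

The remaining variation of $f$, $A$ and $A'$ is at most $C\lambda^{-2}\int_{B(z,\lambda)}|\xi|+C|Y|$. On this disc $de^h\le C\lambda$, because of the pair $a,b$. So the integral is bounded by $C\|\xi\|$. Thus $\tilde f(z)$ and $\tau(z)$ have bounded differentials. The same follows for $\sigma_c$ and $\varsigma_c$, and, by the implicit function theorem, for $\tau(c)$. Averages of functions of $u$ are estimated in the same way as $f$.

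By Hadamard's inequality and Proposition 3.13, the integrand is now bounded by
$$C^N\prod_{F\in\mathcal F_*}a_F^{-M}\prod\|\alpha_i\|_{L^\infty}\le C^N\prod\|\alpha_i\|_{L^\infty}$$
times the Riemannian density.

*Step 4: the volume over $\mathbf b$.*

Let $\mathcal T$ be the set of pairs $(u,\zeta)$ which arise from solutions over $\mathbf b$ with $u(x_0)=y$. For each site and each neck, record the point of a fixed $\varepsilon_1$-net in $X$ nearest to the value of $u$ at a chosen point. This divides $\mathcal T$ into at most $C^N$ parts.

Fix $(u_0,\zeta_0)$ in one part, with linearization $\mathcal L_0$. Use a metric for which $L$ is totally geodesic, and write the other elements of that part as $(\exp_{u_0}\xi,\zeta_0+\zeta)$. By Proposition 3.10(5),
$$|\xi|\le C_*\varepsilon_1,\qquad d\,|\nabla\xi|\le C_*\varepsilon_1e^{-\alpha h}.$$
Hence $x=(\xi,\zeta)$ satisfies $\|x\|\le C\sqrt N$, by (2.4). In this chart the equation reads $\mathcal L_0x=\mathcal N(x)$, where pointwise
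$$|\mathcal N(x)-\mathcal N(x')|\le C_*\varepsilon_1\Big(|\nabla(\xi-\xi')|+e^{-\alpha h}d^{-1}|\xi-\xi'|+\sum|\psi_F||\zeta_F-\zeta'_F|\Big).$$
So two solutions satisfy $\|\mathcal L_0(x-x')\|\le C_*\varepsilon_1\|x-x'\|$.

Let $\mathcal K:=\{x\in\ker\mathcal L_0:\xi(x_0)=0\}$. By Proposition 3.13, for small $\varepsilon_1$ the difference $x-x'$ is within $\frac12\|x-x'\|$ of $\mathcal K$. This part of $\mathcal T$ is therefore the image, under a $2$-Lipschitz map, of a subset of a ball of radius $C\sqrt N$ in $\mathcal K$. The space $\mathcal K$ has the dimension of $\mathcal T$, and the norm in the chart is equivalent to (3.15) up to a factor $C_*$. So the volume of this part is at most that of a Euclidean ball of radius $C\sqrt N$, which is at most $e^{CN}$.

Steps 2, 3 and 4 prove (1). For (2), let the remaining $\xi_F$ and $y$ vary as well. Their coordinate vectors have bounded lifts by Proposition 3.13. ∎

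## 4 The proof of the convergence conjecture

### 4.1 The operations

For fixed parameters, the equation $\bar\partial_Ju=\nu$ is a compact perturbation of the Cauchy–Riemann equation. The spin structure orients its determinant line [FOOO09, Chapter 8]. For a tree with $n$ interior edges, orient the solution set as the outer collar $[0,1]^n\times(\text{corner})$ of the corresponding corner of the space of discs; compare [FOOO20, Chapter 17]. Signs in fiber integrals and in the $A_\infty$ relations are those of [ST22].

**Definition 4.1.** Let $\Omega$ be the space of bounded forms on $L$ with bounded exterior derivative. Set $\mathfrak n_{1,0}:=d$. For $(k,\beta)\ne(1,0)$ set
$$\mathfrak n_{k,\beta}(\alpha_1,\dots,\alpha_k):=\pm\sum_{\mathsf T,j}\frac1{j!}\,(\mathrm{ev}_0)_*\Big(w\,\Theta\wedge\prod_{i=1}^k\mathrm{ev}_i^*\alpha_i\Big),$$
integrating over the part of $\mathcal W_{\mathsf T,j}$ of total class $\beta$.

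In other words, one integrates over the solutions for fixed parameters and then averages over the parameters.

By Proposition 3.10(6), the family $\mathfrak n$ is $\varepsilon$-gapped and the sum is finite. There are at most $C^N$ trees. Hence Theorem 3.14 gives, for the $L^\infty$ operator norms,
$$\sum_{0<\operatorname{wt}(k,\beta)\le E}\|\mathfrak n_{k,\beta}\|\le C^E.\tag{4.2}$$

### 4.2 The $A_\infty$ relations

**Proposition 4.3.** *The maps $\mathfrak n_{k,\beta}$ preserve $\Omega$ and satisfy the curved $A_\infty$ relations.*

*Proof.* Let $\alpha_0,\dots,\alpha_k$ be smooth. Apply Stokes' theorem to $w\Theta\wedge\prod_{i=0}^k\mathrm{ev}_i^*\alpha_i$ on each $\overline{\mathcal W}_{\mathsf T,j}$. This is justified by Lemma A.2, whose hypotheses are Proposition 3.12, Proposition 3.13 and Theorem 3.14(2). Four kinds of terms appear.

1. The terms containing some $d\alpha_i$ are the terms of the relation which involve $\mathfrak n_{1,0}$.

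2. The terms containing $dw$ cancel. Indeed, on the support of $dw_0(\tau(c))$ the candidate $c$ has no effect on the equation, and its parameters integrate to one. So the marking which chooses $c$ and the marking which does not contribute the same integral with opposite signs.

3. On the face $s_e=0$ the edge $e$ is never cut. The equation is that of the tree obtained by contracting $e$, with a nodal disc at the new vertex. The parameters of the features anchored at $e$ integrate to one. So this face cancels the boundary stratum along which the disc at that vertex breaks.

4. On the face $s_e=1$ the edge $e$ is always cut. The two parts of the tree then satisfy independent equations. Their parameters are disjoint, the remaining parameters integrate to one, and $w$ factors. So these faces give the compositions $\mathfrak n_{k_1,\beta_1}(\dots,\mathfrak n_{k_2,\beta_2}(\dots),\dots)$. By the choice of orientations, they occur with the signs of the boundary strata in [FOOO09, Proposition 8.3.3].

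This proves the relations for smooth inputs, as identities of currents. Every element of $\Omega$ is, together with its derivative, a bounded almost everywhere limit of smooth forms. The joint evaluation map is a submersion, so the relations extend to $\Omega$ by dominated convergence. They express $d\,\mathfrak n_{k,\beta}(\alpha_1,\dots,\alpha_k)$ through bounded forms, so $\Omega$ is preserved. ∎

### 4.3 Conclusion of the proof

*Proof of Theorem 1.6.* Fix a metric on $L$, with Green's operator $G$. The inclusion of the harmonic forms, the harmonic projection and the homotopy $d^*G$ are bounded for the $L^\infty$ norm, say by $D$. They preserve $\Omega$. Homological perturbation [FOOO09, Section 5.4] transfers $\mathfrak n$ to a curved $A_\infty$ structure $\mathfrak m$ on $H^*(L;\mathbb R)$. It is a sum over planar trees with vertices labelled by the $\mathfrak n_{k,\beta}$ for $(k,\beta)\ne(1,0)$. Since the weight is additive, $\mathfrak m$ is $\varepsilon$-gapped.

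*Growth.* By (4.2) and Proposition 3.10(6), for small $x>0$,
$$\sum_{(k,\beta)\ne(1,0)}\|\mathfrak n_{k,\beta}\|\,x^{\operatorname{wt}(k,\beta)}(2D)^k\le1 .$$
By induction on the height, the sum over all trees of the products of the norms, weighted by $x^{\operatorname{wt}}$, is at most $2D$. Hence $\sum\|\mathfrak m_{k,\beta}\|x^{\operatorname{wt}(k,\beta)}\le2D$. Since non-zero weights are bounded below, this is the growth estimate.

*Invariance.* Any two systems of choices can be joined by a path. For $(J,\Phi)$ this is Lemma 3.2. Two maps $P$ are joined through their direct sum, and the densities in $\Theta$ form a convex set. The remaining parameters are subject only to successive conditions of the form "sufficiently small" or "sufficiently large", which are uniform on compact families. If $J$ varies, choose $\varepsilon\le\hbar/10$ along the whole path.

Let the path be parametrized by $r\in[0,1]$ and constant near its ends. Repeat the construction with $(\mathrm{ev}_0,r)$ in place of $\mathrm{ev}_0$. The $r$-derivative of the equation has finite norm by Proposition 3.10(5), so $\partial_r$ has a bounded lift. The $r$-derivatives of $\tilde f$ and $\tau$ are bounded as in Step 3 of Theorem 3.14. So Theorem 3.14 and Proposition 4.3 hold in the family.

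After transfer, this yields operations $\mathfrak m^r+dr\wedge\mathfrak c^r$ on $H^*(L;\mathbb R)$, with each coefficient bounded in $r$, which satisfy the $A_\infty$ relations over the interval. The $dr$-component of these relations reads $\partial_r\mathfrak m^r=\pm[\mathfrak m^r,\mathfrak c^r]$. The family $\mathfrak c^r$ is $\varepsilon$-gapped and has positive weight. Its time-ordered exponential is therefore a finite sum of iterated integrals for each $(k,\beta)$. It is an $\varepsilon$-gapped isomorphism between $\mathfrak m^0$ and $\mathfrak m^1$, as in [Fuk10, Theorem 8.2].

Letting only $\varepsilon_0$ vary gives the assertion about arbitrarily small perturbations. ∎

*Proof of Corollary 1.7.* If $\mathfrak m_{k,\beta}\ne0$, then $\|\beta\|\le C\operatorname{wt}(k,\beta)$. For small $c$ this gives
$$|e^{-\theta(\beta)}|\,|b|^k\le e^{-\lambda\operatorname{wt}(k,\beta)/2}.$$
For large $\lambda$, the growth estimate shows that all series converge absolutely and uniformly. ∎

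## A Stokes' theorem

The functions entering Definition 4.1 are continuous up to the nodal strata, but are not known to be smooth there. This appendix shows that finite volume is enough. The only input is the standard gluing theorem.

**Theorem A.1** ([FOOO09, Section 7.1 and Proposition 8.3.3], [FOOO24]). *Let $W$ be the space of solutions of $\bar\partial_Ju=\nu$ on stable marked domains. Assume that $\nu$ is supported away from the nodes and depends smoothly on the domain and on finitely many parameters. Consider a solution with $n_1$ boundary nodes and $n_2$ interior nodes at which the linearization in $u$ and the parameters is surjective.*

*Then a neighborhood of this solution has a homeomorphism $x$ onto an open subset of $\mathbb R^{n_0}\times[0,\infty)^{n_1}\times\mathbb C^{n_2}$ which is a diffeomorphism on each stratum. The components of $x$ can be chosen among Deligne–Mumford coordinates, parameters, and averages of functions of $u$ away from the special points. The boundary orientation is the fiber product orientation, up to the standard sign.*

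In the application, the nodes corresponding to edges of $\mathsf T$ are not glued, and the lengths contribute further factors $[0,1]$.

**Lemma A.2.** *Let $W$ have such charts, with oriented top stratum $W^\circ$ of dimension $n$ and codimension one stratum $\partial W$. Let $\Psi\colon W\to\mathbb R^q$ be continuous, and smooth on each stratum. Suppose that $W^\circ$ and $\partial W$ have Borel metrics of finite volume for which $\Psi$ and the chart coordinates have locally bounded differentials. If $\eta$ is an $(n-1)$-form with compact support in $W$ which is locally the pull-back of a smooth form by $(x,\Psi)$, then*
$$\int_{W^\circ}d\eta=\int_{\partial W}\eta .$$

*Proof.* Enlarge $\Psi$ by a partition of unity built from chart coordinates. This reduces the assertion to a single chart. The graphs of $\Psi$ over $W^\circ$ and over $\partial W$ define rectifiable currents $G$ and $G'$ of locally finite mass. So $\partial G$ is a locally flat chain, supported on the graph over the lower strata.

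Near a point of $\partial W$, the constancy theorem [Fed69, 4.1.31] gives $\partial G=mG'$ for a constant $m$. The projection $x$ maps $G$ to a half-space with multiplicity one, so $m=1$. Hence $\partial G-G'$ is a locally flat $(n-1)$-chain supported on a set of vanishing $\mathcal H^{n-1}$-measure. It is zero by [Fed69, 4.1.20]. ∎
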